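# The Gaussian Ensembles Have Extremal Eigenvalue Fluctuations: Covariance Comparison, Anti-Concentration, and Rigidity for Log-Gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem of proving lower bounds on the fluctuations of the eigenvalues of a random Hermitian matrix. We show that, for every matrix $M$ and in every dimension, the covariance matrix of the ordered eigenvalues of $M+\mathrm{GOE}$ dominates that of the GOE, and likewise for the GUE. The same holds for every random matrix whose negative log-density has Hessian at most the identity. We also prove optimal bounds on the densities of the extreme and bulk eigenvalues. For this class of ensembles, these results answer a question of Chatterjee on tight fluctuation lower bounds.

The results follow from a two-sided comparison theorem for log-gases, in which the Gaussian $\beta$-ensemble plays the role of the Gaussian measure in the Cramér–Rao and Brascamp–Lieb inequalities. Its other half gives optimal variance bounds and Tracy–Widom-type tails for strongly convex potentials, with no regularity assumption. The proof builds a transport map that contracts both distances and eigenvalue gaps, and uses it to carry test vector fields from one ensemble to the other.

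## 1 Introduction

Given a random $n\times n$ Hermitian matrix $H$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$, how small can the fluctuations of $\lambda_i$ be? The basic example is the matrix $G$ with density proportional to $e^{-\|G\|_F^2/2}$. This is the Gaussian Orthogonal Ensemble (GOE, $\beta=1$) in the real case and the Gaussian Unitary Ensemble (GUE, $\beta=2$) in the complex case. Its entries have variance of order $1$, but its eigenvalues fluctuate far less. The variance of $\lambda_1$ is of order $n^{-1/3}$ [LR10, RRV11], and that of a bulk eigenvalue is of order $(\log n)/n$ [Gus05, BMP22].

For other ensembles, lower bounds on the fluctuations are usually obtained by proving a limit theorem. For $H=M+G$, this requires regularity of the spectrum of $M$ near the point of interest (see e.g. [LS15, CP16]). Without such assumptions, one can use the randomness of the trace of $G$ to get $\mathrm{Var}\,\lambda_i\ge1/n$. The Wegner estimate of [APS+17] bounds the density of $\lambda_i$ by $O(\sqrt n)$, which corresponds to the same scale. At the edge, this variance bound is smaller than the Gaussian value by a factor of $n^{2/3}$.

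[Cha19] develops a general method for fluctuation lower bounds and applies it to determinants. Problem 12 of that paper asks for tight lower bounds for other functionals, such as the largest and smallest eigenvalues, in ensembles where none are known.

Upper bounds also rely on regularity. The rigidity estimates for $\beta$-ensembles in [BEY14, BMP22] require a smooth or analytic potential. Strong convexity alone gives only $\mathrm{Var}\,\lambda_i=O(1)$ through the Poincaré inequality.

Thus, one is led to ask whether the Gaussian scales can be obtained from a one-sided bound on the Hessian of the potential, and nothing else.

**Our contributions.** We show that they can, and that the constant in the comparison is $1$. If the Hessian of the negative log-density of $H$ is at most the identity, then every linear combination of the ordered eigenvalues has variance at least its Gaussian value (Theorem 2.1). In particular, $M=0$ minimizes the variance of every eigenvalue of $M+G$.

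A variance bound could be caused by a rare event, so we also bound densities. The extreme eigenvalues have density $O(n^{1/6})$, and the bulk eigenvalues have density $O(\sqrt{n/\log n})$ (Theorem 2.2). These give lower bounds in the sense of [Cha19], namely that no short interval carries probability close to $1$. They are the best possible bounds for this class, since $G$ attains them. The class does not contain matrices with discrete entries or band matrices, and we make no claim about those.

Theorem 2.1 is a case of a comparison theorem for log-gases at every $\beta>0$ (Theorem 2.3), which reverses for strongly convex potentials (Corollary 2.4). An analogue for singular values appears in Section 8.

## 2 Main results

Let $\mathcal W:=\{x\in\mathbb R^n:x_1\ge\dots\ge x_n\}$. For $\beta>0$, $\theta\in\mathbb R^n$, and a symmetric function $V:\mathbb R^n\to\mathbb R\cup\{+\infty\}$, consider the probability measure
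$$\mu_{V,\theta}(dx)\propto\mathbb 1_{\mathcal W}(x)\prod_{i<j}(x_i-x_j)^\beta\,e^{-V(x)+\langle\theta,x\rangle}\,dx,$$
whenever it can be normalized. We omit $\theta$ when $\theta=0$. The subscript $0$ in place of $V$ refers to the potential $|x|^2/2$. Thus $\mu_0$ is the Gaussian $\beta$-ensemble, which for $\beta=1,2$ is the law of the eigenvalues of $G$. Set
$$\sigma(a)^2:=\mathrm{Var}_0\langle a,\lambda\rangle .$$

We call $V$ *semiconcave* if $V=|x|^2/2-\varphi$ with $\varphi$ finite and convex. We call it *strongly convex* if $V=|x|^2/2+\varphi$ with $\varphi$ convex. Other bounds on the Hessian reduce to these by scaling. Constants $c,C>0$ depend only on $\beta$ and on their subscripts.

### 2.1 Variance lower bounds for Hermitian matrices

**Theorem 2.1 (The Gaussian ensembles minimize the covariance).** *Let $H$ be a real symmetric $(\beta=1)$ or complex Hermitian $(\beta=2)$ random matrix with density $e^{-\Phi}$, where $\Phi(H)-\|H\|_F^2/2$ is concave. Then*
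$$\mathrm{Var}\langle a,\lambda(H)\rangle\ \ge\ \sigma(a)^2\qquad\forall a\in\mathbb R^n .$$
*In particular, along any sequence of such matrices,*
$$\liminf_{n\to\infty}n^{1/3}\,\mathrm{Var}\,\lambda_1\ge\frac\beta2\mathrm{Var}(TW_\beta),\qquad\liminf_{n\to\infty}\frac n{\log n}\mathrm{Var}\,\lambda_i\ge\frac2{4-\gamma^2}.$$
*Here $TW_\beta$ has the Tracy–Widom law, $i/n\to t\in(0,1)$, and the semicircle law on $[-2,2]$ has mass $t$ to the right of $\gamma$.*

The proof appears in Section 6. The hypothesis holds for $M+G$, where $M$ is deterministic or independent of $G$. After scaling, it also holds for:

- Gaussian matrices with any mean and any covariance bounded below;
- matrices with independent entries whose log-densities have second derivatives bounded below;
- each matrix of a multi-matrix model whose potential has Hessian bounded above.

An extremal principle of a different kind is proved in [BvH24]. It gives upper bounds on the norm for matrices with a variance pattern.

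### 2.2 Anti-concentration

**Theorem 2.2 (Density bounds).** *Let $\beta\ge1$, $n\geq 2$, and let $V$ be semiconcave. For $a\ne0$, let $\rho_a$ be the density of $\langle a,\lambda\rangle$ under $\mu_V$. Then:*

1. *$\|\rho_a\|_\infty\le C/\sigma(a)$ if $\beta>1$, and $\|\rho_a\|_\infty\le C\sqrt{\log n}/\sigma(a)$ if $\beta=1$.*
2. *The densities of $\lambda_1$ and $\lambda_n$ are at most $Cn^{1/6}$.*
3. *If $\delta n\le i\le(1-\delta)n$, the density of $\lambda_i$ is at most $C_\delta\sqrt{n/\log n}$.*

*In particular, these bounds hold for the matrices in Theorem 2.1.*

The proof appears in Section 7. Parts 2 and 3 have no logarithmic loss, even in the real case. We do not know whether the logarithm in Part 1 is needed.

### 2.3 A comparison theorem for log-gases

**Theorem 2.3 (Comparison with the Gaussian $\beta$-ensemble).** *Let $\beta>0$ and $a,\theta\in\mathbb R^n$. If $V$ is semiconcave, then*
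$$\mathrm{Var}_{V,\theta}\langle a,\lambda\rangle\ge\mathrm{Var}_{0,\theta}\langle a,\lambda\rangle .\tag{1}$$
*Moreover, $\mu_{V,\theta}$ and $\mu_{0,\theta}$ can be coupled so that each gap $\lambda_i-\lambda_{i+1}$ of the first is at least the corresponding gap of the second. If $V$ is strongly convex, both comparisons hold in the opposite direction.*

The proof appears in Section 5. The new assertion is (1) and its reverse. Gap comparisons were proved for Dyson Brownian motion by [Tsa16, Lemma 3.7] and [MV25, Lemma 4.1].

**Corollary 2.4 (Rigidity without regularity).** *Let $V$ be strongly convex. For every $\beta>0$ and $\theta\in\mathbb R^n$,*
$$\mathbb E_V\,e^{\langle\theta,\lambda-\mathbb E_V\lambda\rangle}\le\mathbb E_0\,e^{\langle\theta,\lambda-\mathbb E_0\lambda\rangle}.\tag{2}$$
*If $\beta\ge1$ and $n\ge2$, then $\mathrm{Var}_V\lambda_1\le Cn^{-1/3}$, and $\mathrm{Var}_V\lambda_i\le C_\delta(\log n)/n$ for $\delta n\le i\le(1-\delta)n$. Moreover, for $0\le t\le n^{2/3}$,*
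$$\mathbb P_V\big(\lambda_1-\mathbb E_V\lambda_1\ge tn^{-1/6}\big)\le Ce^{-ct^{3/2}},\qquad\mathbb P_V\big(\lambda_1-\mathbb E_V\lambda_1\le-tn^{-1/6}\big)\le Ce^{-ct^3}.$$

The proof appears in Section 6. The potential may have corners, hard walls, and many-body terms, and may depend on $n$. The tail exponents are those of the Tracy–Widom law, which [LR10] obtained for the Hermite and Laguerre ensembles. For analytic one-cut potentials, [BMP22] prove an upper tail with exponent $3/4$. Their potentials need not be convex, and they center at the edge of the equilibrium measure, while we center at the mean.

## 3 Preliminaries

### 3.1 Roots and the logarithmic barrier

The *positive roots* are the vectors $\alpha=e_i-e_j$ with $i<j$, and the *simple roots* are $\alpha_j=e_j-e_{j+1}$. Sums over $\alpha$ run over the positive roots. We use three facts:

- $\mathcal W=\{x:\langle\alpha_j,x\rangle\ge0\ \ \forall j\}$.
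- Every positive root is a nonnegative combination of simple roots.
- The reflection $s_j$ in $\alpha_j^\perp$ permutes the positive roots other than $\alpha_j$.

Note that $x-y\in\mathcal W$ says exactly that every gap of $x$ is at least the corresponding gap of $y$.

On the interior of $\mathcal W$, define
$$B(x):=-\beta\sum_\alpha\log\langle\alpha,x\rangle,\qquad L(x):=\nabla^2B(x)=\beta\sum_\alpha\frac{\alpha\alpha^\top}{\langle\alpha,x\rangle^2},$$
and set $B=+\infty$ elsewhere. The function $B$ is convex, so $\mu_0$ is log-concave. By Prékopa's theorem, so are its marginals; see [BKM24, Joh26] for other uses of this fact.

Let $\mathcal K$ be the class of convex Lipschitz functions on $\mathbb R^n$ whose subgradients lie in $\mathcal W$. Equivalently, $\mathcal K$ consists of the finite suprema of affine functions with slopes in a bounded subset of $\mathcal W$. It is closed under nonnegative combinations and under averages of translates. It is also closed under finite-valued suprema and pointwise limits of families with bounded Lipschitz constants.

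### 3.2 Estimates for the Gaussian $\beta$-ensemble

Let $\beta\ge1$, $\lambda\sim\mu_0$, and $y:=\sqrt{2/(\beta n)}\,\lambda$.

**(F1)** [LR10] For $0<\varepsilon\le1$,
$$\mathbb P(y_1\ge2+2\varepsilon)\le Ce^{-cn\varepsilon^{3/2}},\qquad \mathbb P(y_1\le2-2\varepsilon)\le Ce^{-cn^2\varepsilon^3}.$$
For $\varepsilon>1$, the first probability is at most $Ce^{-cn\varepsilon^2}$.

**(F2)** [RRV11] The pair $n^{2/3}(y_1-2,\,y_2-2)$ converges in law to a pair of almost surely distinct points. The first has the law of $TW_\beta$.

**(F3)** [BMP22] With $i$ and $\gamma$ as in Theorem 2.1, $ny_i/\sqrt{\log n}$ converges in law, after centering, to $N\big(0,\frac4{\beta(4-\gamma^2)}\big)$.

**(F4)** [BMP22, Theorem 1.1] For $z=2+\mathrm i\eta$ with $0<\eta\le c$, we have $\mathbb E\big|\frac1n\sum_j(y_j-z)^{-1}-m_{sc}(z)\big|\le\frac C{n\eta}$. Here $m_{sc}$ is the Stieltjes transform of the semicircle law.

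**(F5)** [Joh26, Section 2] For $\delta n\le j\le(1-\delta)n$, we have $\mathbb E(\lambda_j-\lambda_{j+1})\ge c_\delta n^{-1/2}$.

Weak convergence of log-concave laws implies convergence of their moments. Hence (F2) and (F3) give
$$\mathrm{Var}_0\lambda_1\sim\frac\beta2\mathrm{Var}(TW_\beta)\,n^{-1/3},\qquad\mathrm{Var}_0\lambda_i\sim\frac{2\log n}{(4-\gamma^2)n}.\tag{3}$$

## 4 Overview of proofs

### 4.1 Why the classical inequalities do not suffice

For a probability density $e^{-\Psi}$ with $\Psi$ convex, the Cramér–Rao and Brascamp–Lieb [BL76] inequalities give
$$(\mathbb E\nabla^2\Psi)^{-1}\preceq\mathrm{Cov}\preceq\mathbb E[(\nabla^2\Psi)^{-1}].$$
For $\mu_0$, the Hessian is $I+L$, and it decreases when the gaps widen. A gap comparison therefore bounds each side by its Gaussian counterpart. Unfortunately, neither inequality is an equality for $\mu_0$. Worse, $\mathbb E_0L$ is infinite in the real case.

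### 4.2 Transporting vector fields

We use instead an exact variational formula for the variance, of the kind used in [HS94, BBN03]:
$$\mathrm{Var}\langle a,x\rangle=\sup_Y\ \mathbb E\big[2\langle a,Y\rangle-\mathrm{tr}\big((DY)^2\big)-\langle Y,\nabla^2\Psi\,Y\rangle\big].$$
The supremum is over vector fields, and it is approached by gradient fields.

Suppose that a map $T$ pushes one ensemble onto another. We take a nearly optimal field $\nabla u$ for the second ensemble and use $Y=\nabla u\circ T$ for the first. The linear term is unchanged. The second term does not grow if $T$ is $1$-Lipschitz, and the third does not grow if $T$ shrinks every gap. So it suffices to find a map with both properties.

### 4.3 Constructing the map

We use the heat-flow construction that [KM12] introduced to generalize the contraction theorem of [Caf00]. For it to give both properties, the Dyson semigroup must preserve the functions $e^{\pm\varphi}$ with $\varphi\in\mathcal K$. The slopes stay in $\mathcal W$ because Dyson's dynamics preserves the order of the gaps. Convexity is preserved because the total force on the top $k$ particles is a convex function of the configuration. To avoid the singularities of $B$, we run the argument for its Moreau envelope, which retains both features.

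## 5 Comparison of log-gases: Proof of Theorem 2.3

### 5.1 Smoothing the barrier

The first lemma is a resolvent form of the gap comparison of [Tsa16, MV25].

**Lemma 5.1 (Gap comparison).** *If $y$ is in the interior of $\mathcal W$ and $\varepsilon>0$, then $(I+\varepsilon L(y))^{-1}$ maps $\mathcal W$ into $\mathcal W$.*

*Proof.* Write $L=L(y)$. We first show that
$$q\in\mathcal W\ \text{ and }\ \langle\alpha_j,q\rangle=0\quad\Longrightarrow\quad\langle\alpha_j,Lq\rangle\le0.\tag{4}$$
We have $\langle\alpha_j,Lq\rangle=\beta\sum_\alpha\langle\alpha,\alpha_j\rangle\langle\alpha,q\rangle\langle\alpha,y\rangle^{-2}$. The terms with $\alpha=\alpha_j$ or $\alpha\perp\alpha_j$ vanish. The other roots come in pairs $\alpha$ and $\alpha'=s_j\alpha$, with $\langle\alpha,\alpha_j\rangle>0$. For such a pair,
$$\langle\alpha',\alpha_j\rangle=-\langle\alpha,\alpha_j\rangle,\qquad\langle\alpha',q\rangle=\langle\alpha,q\rangle\ge0,\qquad0<\langle\alpha',y\rangle<\langle\alpha,y\rangle.$$
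So each pair contributes a nonpositive amount, which proves (4).

Now let $w\in\mathcal W$ and $v=(I+\varepsilon L)^{-1}w$. Let $q$ be the Euclidean projection of $v$ onto $\mathcal W$. By the optimality conditions, $r:=q-v=\sum_jr_j\alpha_j$, with $r_j\ge0$ and $r_j\langle\alpha_j,q\rangle=0$. Thus $\langle r,q\rangle=0$, and $\langle r,Lq\rangle\le0$ by (4). Therefore
$$0\le\langle r,w\rangle=\langle r,(I+\varepsilon L)q\rangle-\langle r,(I+\varepsilon L)r\rangle\le-|r|^2.$$
Hence $v=q\in\mathcal W$. ∎

Define the Moreau envelope
$$B_\varepsilon(x):=\min_y\Big\{B(y)+\frac{|x-y|^2}{2\varepsilon}\Big\},$$
and let $\pi(x)$ be the minimizer. It lies in the interior of $\mathcal W$ and solves $x=\pi+\varepsilon\nabla B(\pi)$, so it is a smooth function of $x\in\mathbb R^n$. We have $\nabla B_\varepsilon=(x-\pi)/\varepsilon$ and $0\preceq\nabla^2B_\varepsilon\preceq I/\varepsilon$. Also, $B_\varepsilon\uparrow B$ as $\varepsilon\downarrow0$.

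**Lemma 5.2.** *For every $w\in\mathcal W$, the function $\psi(x)=\langle w,\pi(x)\rangle$ belongs to $\mathcal K$.*

*Proof.* The Jacobian $J=D\pi=(I+\varepsilon L(\pi))^{-1}$ is symmetric and has norm at most $1$. So $\nabla\psi=Jw$ is bounded, and it lies in $\mathcal W$ by Lemma 5.1. Differentiating $x=\pi+\varepsilon\nabla B(\pi)$ twice in a direction $v$ gives
$$\partial_v^2\psi=-\varepsilon\,D^3B(\pi)[Jw,Jv,Jv]=2\varepsilon\beta\sum_\alpha\frac{\langle\alpha,Jw\rangle\langle\alpha,Jv\rangle^2}{\langle\alpha,\pi\rangle^3}\ge0.\qquad∎$$

**Definition 5.3.** A smooth function $U:\mathbb R^n\to\mathbb R$ is *admissible* if:

- $\nabla^2U\succeq I$, and all derivatives of $U$ of order at least two are bounded;
- for all sufficiently small $\tau>0$, the map $F_\tau(x):=x-\tau\nabla U(x)$ satisfies $\langle w,F_\tau\rangle\in\mathcal K$ for every $w\in\mathcal W$.

Consider $U_\varepsilon:=|x|^2/2-\langle\theta,x\rangle+B_\varepsilon$. For this function,
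$$F_\tau(x)=\Big(1-\tau-\frac\tau\varepsilon\Big)x+\frac\tau\varepsilon\pi(x)+\tau\theta.$$
By Lemma 5.2, it satisfies the second condition. Convolution with a centered Gaussian preserves that condition and makes the higher derivatives bounded. Thus $U_\varepsilon$ is a uniform limit of admissible functions.

If $U$ is admissible and $w\in\mathcal W$, then $\langle w,\nabla U\rangle$ is concave, so $\partial_w\nabla^2U\preceq0$. Consequently,
$$x-y\in\mathcal W\quad\Longrightarrow\quad\nabla^2U(x)\preceq\nabla^2U(y).\tag{5}$$

### 5.2 A contraction that shrinks every gap

**Proposition 5.4.** *Let $U$ be admissible, and let $\varphi\in\mathcal K$ be smooth with bounded derivatives of all positive orders. Let $\mu\propto e^{-U}$ and $\nu_\pm\propto e^{-U\pm\varphi}$ be probability measures on $\mathbb R^n$. There are $1$-Lipschitz maps $T_\pm$, with $x-T_\pm(x)\in\mathcal W$ for all $x$, such that $T_+$ pushes $\nu_+$ to $\mu$ and $T_-$ pushes $\mu$ to $\nu_-$.*

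*Proof.* Let $P_t$ be the semigroup generated by $\Delta-\nabla U\cdot\nabla$, and let $\ell$ be the Lipschitz constant of $\varphi$. Fix a sign and set
$$\varphi_t:=\pm\log P_te^{\pm\varphi}.$$
The bounds on the derivatives of $U$ and $\varphi$ make $\varphi_t(x)$ smooth on $[0,\infty)\times\mathbb R^n$.

**Step 1. The function $\varphi_t$ lies in $\mathcal K$ and is $e^{-t}\ell$-Lipschitz.** Consider the Euler scheme $x\mapsto F_\tau(x)+\sqrt{2\tau}\,\xi$, where $\xi$ is a standard Gaussian vector. One step replaces a function $\psi\in\mathcal K$ by $\tilde\psi\circ F_\tau$, where
$$\tilde\psi(x):=\pm\log\mathbb E\,e^{\pm\psi(x+\sqrt{2\tau}\xi)}.$$
The function $\tilde\psi$ is convex, by Hölder's inequality for the sign $+$ and by Prékopa's theorem for the sign $-$. Its gradient is a weighted average of gradients of $\psi$. So $\tilde\psi\in\mathcal K$, and its Lipschitz constant is no larger than that of $\psi$.

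Write $\tilde\psi$ as a supremum of affine functions with slopes in $\mathcal W$. Admissibility then gives $\tilde\psi\circ F_\tau\in\mathcal K$. For small $\tau$ we have $0\preceq DF_\tau\preceq(1-\tau)I$, so the Lipschitz constant is multiplied by at most $1-\tau$.

Iterate $k$ times with $\tau=t/k$, and let $k\to\infty$. The scheme converges in law to the diffusion, with uniform Gaussian tails, because $\nabla U$ is Lipschitz. Hence the iterates converge pointwise to $\varphi_t$, which proves the claim.

**Step 2. The flow.** Let $\nu_t\propto e^{-U\pm\varphi_t}$. The normalizing constant does not depend on $t$, since $\mu$ is invariant for $P_t$. The equation for $P_t$ becomes
$$\partial_t\nu_t=\pm\,\mathrm{div}(\nu_t\nabla\varphi_t).$$
So the flow $S_t$ of the smooth bounded vector field $\mp\nabla\varphi_t$ pushes $\nu_\pm$ to $\nu_t$. By Step 1, $\nu_t\to\mu$ in total variation as $t\to\infty$.

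For the sign $+$, the map $S_t$ is a flow along $-\nabla\varphi_s$. For the sign $-$, the same is true of $S_t^{-1}$, with time reversed. Such a flow is $1$-Lipschitz, because each $\varphi_s$ is convex. It subtracts from each point an integral of the vectors $\nabla\varphi_s$, which lies in $\mathcal W$ and has norm at most $\ell$.

By the Arzelà–Ascoli theorem, these maps converge locally uniformly along a sequence $t\to\infty$. The limit has the stated properties. ∎

### 5.3 Transferring the variance

**Proposition 5.5.** *Let $\nu\propto e^{-\Psi}$ and $\nu'\propto e^{-\Psi'}$ be probability measures on $\mathbb R^n$ with Gaussian tails, where $\Psi,\Psi'$ are smooth with bounded Hessians. Suppose that a $1$-Lipschitz map $T$ pushes $\nu$ to $\nu'$, and that $\nabla^2\Psi(x)\preceq\nabla^2\Psi'(T(x))$ for all $x$. Then $\mathrm{Cov}(\nu')\preceq\mathrm{Cov}(\nu)$.*

*Proof.* For a bounded Lipschitz vector field $Y$, let $\delta Y:=\langle Y,\nabla\Psi\rangle-\mathrm{div}\,Y$. Integration by parts gives $\mathbb E_\nu\delta Y=0$ and
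$$\mathbb E_\nu[\langle a,x\rangle\,\delta Y]=\mathbb E_\nu\langle a,Y\rangle,\qquad\mathbb E_\nu(\delta Y)^2=\mathbb E_\nu\big[\mathrm{tr}\big((DY)^2\big)+\langle Y,\nabla^2\Psi\,Y\rangle\big].\tag{6}$$
These identities extend from smooth fields to Lipschitz fields by mollification and dominated convergence. Define $\delta'$ in the same way from $\Psi'$.

Let $u\in C_c^\infty(\mathbb R^n)$ and $Y=\nabla u\circ T$. Almost everywhere,
$$\mathrm{tr}\big((DY)^2\big)\le\|DY\|_F^2=\|(\nabla^2u\circ T)\,DT\|_F^2\le\|\nabla^2u\circ T\|_F^2.$$
Write $f=\langle a,x\rangle-\mathbb E_{\nu'}\langle a,x\rangle$. Then
$$\begin{aligned}\mathrm{Var}_\nu\langle a,x\rangle&\ge2\,\mathbb E_\nu[\langle a,x\rangle\,\delta Y]-\mathbb E_\nu(\delta Y)^2\\&\ge\mathbb E_{\nu'}\big[2\langle a,\nabla u\rangle-\|\nabla^2u\|_F^2-\langle\nabla u,\nabla^2\Psi'\,\nabla u\rangle\big]\\&=\mathbb E_{\nu'}\big[2f\,\delta'\nabla u-(\delta'\nabla u)^2\big]\\&=\mathrm{Var}_{\nu'}\langle a,x\rangle-\mathbb E_{\nu'}(f-\delta'\nabla u)^2.\end{aligned}$$
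The second line uses (6) and the hypotheses on $T$. The third uses (6) for $\nu'$ and the symmetry of $\nabla^2u$.

The functions $\delta'\nabla u$, with $u\in C_c^\infty$, are dense in the mean-zero subspace of $L^2(\nu')$ (see e.g. [CFM04]). So the last term can be made arbitrarily small. ∎

### 5.4 Completing the proof

**Step 1. Smooth potentials on $\mathbb R^n$.** Let $U$ and $\varphi$ be as in Proposition 5.4. By (5) and the convexity of $\varphi$,
$$\nabla^2(U-\varphi)(x)\preceq\nabla^2U(T_+x),\qquad\nabla^2U(x)\preceq\nabla^2(U+\varphi)(T_-x).$$
Proposition 5.5 gives
$$\mathrm{Cov}(\nu_-)\preceq\mathrm{Cov}(\mu)\preceq\mathrm{Cov}(\nu_+).$$
The maps $T_\pm$ give couplings of the gaps.

Both conclusions pass to limits in which the measures and their second moments converge. For the couplings, this follows from tightness and the fact that $\{(x,y):x-y\in\mathcal W\}$ is closed.

**Step 2. Removing the smoothing.** By uniform approximation, the conclusions hold for $U=U_\varepsilon$ and every $\varphi\in\mathcal K$. Now let $\varepsilon\downarrow0$. We have $e^{-B_\varepsilon}\downarrow e^{-B}$, and $e^{-B_1}$ grows at most exponentially. By dominated convergence, the theorem holds whenever $V=|x|^2/2\mp\varphi$ on $\mathcal W$ with $\varphi\in\mathcal K$.

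**Step 3. General potentials.** Let $\varphi$ be symmetric and convex. After a change on a null set, it is lower semicontinuous, and hence the supremum of countably many affine functions $\langle g_k,x\rangle+c_k$.

By symmetry, rearranging $g_k$ in decreasing order gives another minorant of $\varphi$. On $\mathcal W$, the rearranged minorant is at least as large as the original. So, on $\mathcal W$, the function $\varphi$ is an increasing limit of functions in $\mathcal K$.

In the strongly convex case, we conclude by dominated convergence. In the semiconcave case, we conclude by monotone convergence, noting that (1) is trivial if its left side is infinite. ∎

## 6 Variance and tail bounds: Proofs of Theorem 2.1 and Corollary 2.4

*Proof of Theorem 2.1.* Let $\chi(H)=\|H\|_F^2/2-\Phi(H)$, which is convex. By Weyl's integration formula, the eigenvalues have law $\mu_V$ with $V=|x|^2/2-\varphi$, where
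$$\varphi(x)=\log\int e^{\chi(O\,\mathrm{diag}(x)\,O^*)}\,dO.$$
Here $dO$ is Haar measure on the orthogonal or unitary group. The function $\varphi$ is finite and symmetric, and it is convex by Hölder's inequality. Apply Theorem 2.3 and (3). ∎

*Proof of Corollary 2.4.* The logarithm of the left side of (2), evaluated at $s\theta$, vanishes to first order at $s=0$. Its second derivative in $s$ is $\mathrm{Var}_{V,s\theta}\langle\theta,\lambda\rangle$. The same is true of the right side, with $0$ in place of $V$. Integrating Theorem 2.3 twice gives (2). The variance bounds follow from Theorem 2.3 and (3).

For the tails, let $X=n^{1/6}(\lambda_1-\mathbb E\lambda_1)$. By (F1) and (F2), under $\mu_0$,
$$\mathbb P_0(X\ge t)\le Ce^{-ct^{3/2}}\quad(t\ge0),\qquad\mathbb P_0(X\le-t)\le Ce^{-ct^3}\quad(0\le t\le n^{2/3}).$$
Since the law of $X$ is log-concave, the second bound extends to $Ce^{-cn^{4/3}t}$ for $t\ge n^{2/3}$. Integrating these tails gives
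$$\mathbb E_0e^{sX}\le Ce^{Cs^3}\quad(s\ge0),\qquad\mathbb E_0e^{-sX}\le Ce^{Cs^{3/2}}\quad(0\le s\le cn^{4/3}).$$
By (2), the same bounds hold under $\mu_V$. Apply Markov's inequality with $s=c'\sqrt t$ and with $s=c't^2$, respectively, for a small constant $c'$. ∎

## 7 Anti-concentration: Proof of Theorem 2.2

Write $\Delta_\alpha=\langle\alpha,\lambda\rangle$ and $m_\alpha^2=\mathbb E_0\Delta_\alpha^2$. We bound the density by translating the spectrum in a fixed direction. The cost involves the inverse squares of the gaps. As observed in [MV25], these are integrable in the complex case but not in the real case, where we must truncate.

### 7.1 The cost of a translation

**Lemma 7.1 (Small gaps).** *Let $\kappa=\beta$ if $\alpha$ is simple, and $\kappa=2\beta$ otherwise. Under $\mu_0$, the density of $\Delta_\alpha$ at $r\in(0,cm_\alpha)$ is at most $Cr^\kappa/m_\alpha^{\kappa+1}$.*

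*Proof.* The density of $\mu_0$ divided by $\Delta_\alpha^\kappa$ is log-concave. This is clear if $\alpha$ is simple. Otherwise, write $\alpha=\alpha'+\alpha''$ as a sum of two positive roots, and use the concavity of $uv/(u+v)$ on $(0,\infty)^2$. By Prékopa's theorem, $\Delta_\alpha$ has density $r^\kappa f(r)$ with $f$ log-concave.

For any $R>0$, there is $r_1\in[R,2R]$ with $f(r_1)\le R^{-\kappa-1}$, since the total mass is $1$. Suppose that $f(r_0)>eR^{-\kappa-1}$ for some $r_0<R$. Log-concavity then gives
$$f(r)\le R^{-\kappa-1}e^{-(r-r_1)/(2R)}\qquad\forall r\ge r_1.$$
Integrating yields $m_\alpha\le C_0R$. For $R=m_\alpha/(2C_0)$ this is false, so $f\le eR^{-\kappa-1}$ on $(0,R)$. ∎

**Lemma 7.2.** *Let $V$ be semiconcave, let $\langle a,h\rangle=1$, and set $Q(h):=|h|^2+\beta\sum_\alpha\langle\alpha,h\rangle^2/m_\alpha^2$. If $\beta>1$, then $\|\rho_a\|_\infty^2\le CQ(h)$. If $\beta=1$, then for every index $i$,*
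$$\|\rho_a\|_\infty^2\le CQ(h)+C\sum_{j=1}^{n-1}\frac{(h_j-h_{j+1})^2}{m_{\alpha_j}^2}\log(2+|j-i|).\tag{7}$$

*Proof.* Density bounds pass to limits in total variation. By the approximations in Section 5.4, we may assume that $\varphi\in\mathcal K$ is smooth with bounded derivatives. The density $p$ of $\mu_V$ vanishes on $\partial\mathcal W$, so there are no boundary terms below. With $s:=\partial_h\log p$,
$$2\|\rho_a\|_\infty\le\|\rho_a'\|_1\le\mathbb E_V|s|.$$

Fix numbers $r_\alpha>0$, and write $s=s_1+s_2$, where
$$s_1=\langle h,\nabla\varphi-\lambda\rangle+\beta\sum_\alpha\frac{\langle\alpha,h\rangle}{\Delta_\alpha+r_\alpha},\qquad s_2=\beta\sum_\alpha\frac{\langle\alpha,h\rangle\,r_\alpha}{\Delta_\alpha(\Delta_\alpha+r_\alpha)}.$$
Since $\varphi$ is convex,
$$-\partial_hs_1\le Z:=|h|^2+\beta\sum_\alpha\frac{\langle\alpha,h\rangle^2}{(\Delta_\alpha+r_\alpha)^2}.$$
For $K>0$, let $\zeta=\tanh(s_1/K)$. Then $|s_1|\le s_1\zeta+K$, so $|s|\le s\zeta+K+2|s_2|$. Integration by parts gives $\mathbb E_V[s\zeta]=-\mathbb E_V\partial_h\zeta\le\mathbb E_VZ/K$. Optimizing over $K$, we get
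$$\|\rho_a\|_\infty\le(\mathbb E_VZ)^{1/2}+\mathbb E_V|s_2|.$$
Both $Z$ and the absolute value of each term of $s_2$ are decreasing functions of the gaps. The coupling in Theorem 2.3 therefore gives
$$\|\rho_a\|_\infty\le(\mathbb E_0Z)^{1/2}+\beta\sum_\alpha|\langle\alpha,h\rangle|\;\mathbb E_0\frac{r_\alpha}{\Delta_\alpha(\Delta_\alpha+r_\alpha)}.\tag{8}$$

If the exponent $\kappa$ in Lemma 7.1 exceeds $1$, then $\mathbb E_0\Delta_\alpha^{-2}\le C/m_\alpha^2$. For these roots, we let $r_\alpha\to0$, and their terms in the sum in (8) vanish. This settles the case $\beta>1$.

If $\beta=1$, only the simple roots remain. Take $r_{\alpha_j}=\varepsilon_jm_{\alpha_j}$ with $\varepsilon_j=(2+|j-i|)^{-2}$. For $\alpha=\alpha_j$, Lemma 7.1 gives
$$\mathbb E_0(\Delta_\alpha+r_\alpha)^{-2}\le\frac{C\log(1/\varepsilon_j)}{m_\alpha^2},\qquad\mathbb E_0\frac{r_\alpha}{\Delta_\alpha(\Delta_\alpha+r_\alpha)}\le\frac{C\varepsilon_j\log(1/\varepsilon_j)}{m_\alpha}.$$
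Since $\sum_j\varepsilon_j^2\log^2(1/\varepsilon_j)\le C$, the Cauchy–Schwarz inequality bounds the sum in (8) by $C\sqrt{Q(h)}$. This proves (7). ∎

### 7.2 Completing the proof

**Part 1.** Let $\bar A=I+\beta\sum_\alpha\alpha\alpha^\top/m_\alpha^2$ and $g=\bar A^{-1}a$. Then $\langle a,g\rangle=Q(g)$ and
$$a=g+\beta\sum_\alpha\frac{\langle\alpha,g\rangle}{m_\alpha^2}\,\alpha.$$
Take the inner product of this identity with any vector $v$ and apply the Cauchy–Schwarz inequality:
$$\langle a,v\rangle^2\le\Big(|g|^2+\beta\sum_\alpha\frac{\langle\alpha,g\rangle^2\Delta_\alpha^2}{m_\alpha^4}\Big)\langle v,(I+L(\lambda))v\rangle.$$
So the first factor on the right is an upper bound for $\langle a,(I+L(\lambda))^{-1}a\rangle$. Its expectation under $\mu_0$ is $Q(g)$. The Brascamp–Lieb inequality gives $\sigma(a)^2\le Q(g)$.

The vector $h=g/Q(g)$ satisfies $\langle a,h\rangle=1$ and $Q(h)=1/Q(g)\le\sigma(a)^{-2}$. Part 1 now follows from Lemma 7.2, because the sum in (7) is at most $CQ(h)\log n$.

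For $\beta>1$, Parts 2 and 3 follow from Part 1 and (3). It remains to prove them for $\beta=1$.

**Part 2.** By reflection, it suffices to treat $\lambda_1$. We claim that
$$m_{e_1-e_l}\ge c\,l^{2/3}n^{-1/6}\qquad(2\le l\le n).\tag{9}$$
Use the variables $y$ of Section 3.2, and let $N$ be the number of $y_j$ in $[2-\eta,2+\eta]$. Then
$$N\le2\eta\,\mathrm{Im}\sum_j(y_j-2-\mathrm i\eta)^{-1}.$$
Since $\mathrm{Im}\,m_{sc}(2+\mathrm i\eta)\le C\sqrt\eta$, (F4) gives $\mathbb E_0N\le C(n\eta^{3/2}+1)$.

Take $\eta=c_0(l/n)^{2/3}$ with $c_0$ small. For $l$ at least a large constant $l_0$, Markov's inequality gives $\mathbb P_0(N\ge l)\le1/4$, and (F1) gives $\mathbb P_0(|y_1-2|>\eta/2)\le1/4$. Outside these two events, $y_1-y_l\ge\eta/2$. This proves (9) for $l\ge l_0$. For $l<l_0$, it follows from (F2).

Now apply (7) with $h=e_1$ and $i=1$:
$$\|\rho_{e_1}\|_\infty^2\le C\Big(1+n^{1/3}\sum_{l\ge2}l^{-4/3}\Big)\le Cn^{1/3}.$$

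**Part 3.** We may assume that $n$ is large in terms of $\delta$, since Part 1 covers bounded $n$. Let $R=\delta n/2$ and
$$h_j=\Big(1-\frac{\log(1+|j-i|)}{\log R}\Big)_+ .$$
Then $h_i=1$ and $|h|^2\le Cn/\log^2R$.

If $h_j\ne h_l$, then one of the two indices is within distance $R$ of $i$. So at least $c_\delta|j-l|$ of the gaps between them have index in $[\delta n/4,(1-\delta/4)n]$. By (F5), $m_{e_j-e_l}\ge c_\delta|j-l|/\sqrt n$.

For fixed $j$ with $k=|j-i|<R$, we have
$$\sum_{l:\,|l-i|>k}\frac{(h_j-h_l)^2}{(j-l)^2}\le\frac2{\log^2R}\sum_{d\ge1}\frac{\log^2(1+d/(1+k))}{d^2}\le\frac C{(1+k)\log^2R}.$$
Summing over $j$ gives $Q(h)\le C_\delta n/\log n$. The remaining sum in (7) is at most
$$\frac{C_\delta n}{\log^2R}\sum_{k\ge0}\frac{\log(2+k)}{(1+k)^2}\le\frac{C_\delta n}{\log^2n}.$$
Hence $\|\rho_{e_i}\|_\infty^2\le C_\delta n/\log n$. ∎

## 8 Singular values

Let $m\ge n$. Let $Z$ be a real $(\beta=1)$ or complex $(\beta=2)$ $m\times n$ matrix with density proportional to $e^{-\|Z\|_F^2/2}$. Denote by $s(\cdot)$ the vector of ordered singular values.

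**Theorem 8.1 (Comparison for singular values).** *For every deterministic $m\times n$ matrix $A$ over the same field,*
$$\mathrm{Cov}\,s(A+Z)\succeq\mathrm{Cov}\,s(Z).$$
*Moreover, $\mathrm{Cov}\,s(Z)\preceq\mathrm{Cov}(\mu_0)$. In particular, the largest and smallest singular values of $Z$ have variance at most $Cn^{-1/3}$, uniformly in $m$.*

*Proof.* Let $b=\beta(m-n+1)-1\ge0$. On the cone $\{x_1\ge\dots\ge x_n\ge0\}$, the density of $s(Z)$ is proportional to
$$\prod_{i<j}(x_i-x_j)^\beta(x_i+x_j)^\beta\prod_ix_i^b\;e^{-|x|^2/2}.$$
This is $\mu_V$ for a strongly convex $V$ that is infinite outside the positive orthant. Theorem 2.3 gives the second claim.

For the first claim, replace $\mathcal W$ by this cone. Take the positive roots to be $e_i\pm e_j$ for $i<j$, with weight $\beta$, and $e_i$, with weight $b$. The simple roots are the $e_j-e_{j+1}$ and $e_n$.

The three facts in Section 3.1 hold for this root system, and the weights are invariant under the reflections. These are the only properties of the roots used in Section 5. So that section applies, with signed permutations in place of permutations. The case $b=0$ follows by letting $b\downarrow0$ in Step 2 of Section 5.4.

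The density of $s(A+Z)$ is proportional to that of $s(Z)$ times $e^{\varphi}$, where
$$\varphi(x)=\log\iint\exp\big(\mathrm{Re}\,\mathrm{tr}(A^*O_1\,\mathrm{diag}(x)\,O_2^*)\big)\,dO_1\,dO_2.$$
Here $O_1$ is a uniformly random $m\times n$ matrix with orthonormal columns, and $O_2$ is Haar distributed. The function $\varphi$ is convex and invariant under signed permutations, so (1) applies. ∎
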